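\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Mm}{\mathbf{M}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ngklt}{\operatorname{Ngklt}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\MA}{\operatorname{MA}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{deflem}[thm]{Definition-Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Generalized lc pairs on Calabi--Yau moduli spaces]{On generalized lc pairs on moduli spaces of Calabi--Yau manifolds}
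\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 14J32, 14D07}

\begin{abstract}
We equip the Baily--Borel compactification of a moduli space of polarized Calabi--Yau manifolds with a generalized sub-lc pair. Its log canonical class is a multiple of the Hodge bundle, and its non-klt locus is exactly the boundary at infinite distance. A negative coefficient can occur only where the normalization of the deformation space ramifies. If there is no such ramification in codimension one, or if the moduli space is of Hermitian type, we deduce the effective adjunction conjecture with a constant depending only on the middle Betti number. For fibers of dimension at most four, the constant depends only on the dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\Cc$.

For a contraction $f:X\to Z$ with $K_X+B\sim_{\Qq,Z}0$, the canonical bundle formula reads
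$$K_X+B\sim_{\Qq}f^*(K_Z+B_Z+\Mm^Z_Z).$$
Its usefulness depends on how much is known about the moduli part $\Mm^Z$. Jiao, Liu and Xie \cite{JLX22} showed that log abundance of the nef part passes through this formula. They used it as a substitute for the $\mathbf b$-semi-ampleness conjectured in \cite[Conjecture 7.13]{PS09}, which has since been proved by Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT25}.

What is still missing from \cite[Table 1]{JLX22} is control of the coefficients. This is the \emph{effective adjunction conjecture} \cite[Conjecture 7.13.3]{PS09}: a bounded multiple of $\Mm^Z$ should be base-point-free. Known cases include curve and surface fibers \cite{PS09,Fuj03,ABB+23}, abelian and primitive symplectic fibers with a bound on the second Betti number \cite{EFG+25}, and fibers with big boundary \cite[Corollary 5.15]{HLS26}. In these cases the fibers are bounded or their periods lie in a Shimura variety. Neither tool is available for general Calabi--Yau manifolds. In this paper we apply the theory of generalized pairs to the moduli space itself.

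A \emph{Calabi--Yau manifold} is a smooth projective variety $F$ of dimension $d\ge2$ with $K_F\sim0$ and $H^1(F,\Oo_F)=0$. Throughout, $\MM$ is a connected component of the moduli stack of Calabi--Yau manifolds of dimension $d$ with an ample numerical class, and $h:=\dim\MM$. By \cite{BFMT25}, the coarse space of $\MM$ has a normal projective \emph{Baily--Borel compactification} $Y$, on which the Hodge bundle extends to an ample $\Qq$-divisor $\lambda$. Let $Y_\infty\subset Y$ be the boundary at infinite Weil--Petersson distance (Definition \ref{defn: type}).

The classical Baily--Borel compactification underlies an lc pair, by a theorem of Alexeev \cite{Ale96}. This suggests the following.

\begin{ques}\label{ques: main}
\begin{enumerate}
\item What are the singularities of $Y$, in particular along $Y_\infty$?
\item Is there a base-point-free multiple of $\lambda$ that does not depend on the degree of the polarization?
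\end{enumerate}
\end{ques}

\noindent\textbf{Singularities of the Baily--Borel compactification}. Our answer involves one possible pathology of deformation spaces.

\begin{defn}[cf. Definition \ref{defn: cuspidal}]
Consider the closure of the members of $\MM$ in a Hilbert scheme of varieties with canonical singularities. A prime divisor on $Y$ is \emph{cuspidal} if it is dominated by a divisor along which the normalization of this closure ramifies.
\end{defn}

There is no cuspidal divisor if these closures are normal, or just seminormal, in codimension one. When $d=3$, terminal threefolds never give rise to one, because they are unobstructed \cite{Nam94}.

\begin{thm}\label{thm: main}
There is a $\Qq$-g-sub-pair $(Y,B_Y,\Mm)$ such that
\begin{enumerate}
\item $K_Y+B_Y+\Mm_Y\sim_{\Qq}(h+1)\lambda$,
\item $(Y,B_Y,\Mm)$ is sub-glc and $\Ngklt(Y,B_Y,\Mm)=Y_\infty$, and
\item every component of $B_Y$ with negative coefficient is cuspidal.
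\end{enumerate}
\end{thm}

\begin{cor}\label{cor: singularities}
Let $y\in Y$ be a point that lies on no cuspidal divisor. Then:
\begin{enumerate}
\item $Y$ and $Y_\infty$ are Du Bois near $y$.
\item If $y\notin Y_\infty$, then $Y$ is of klt type near $y$.
\item If $d\le4$, then there is a $\Qq$-divisor $\Delta$ with $K_Y+\Delta\sim_{\Qq}(h+3)\lambda$ such that $(Y,\Delta)$ is an lc pair near $y$.
\end{enumerate}
\end{cor}

\noindent\textbf{Effective adjunction}. Let $\phi$ be Euler's function. For a positive integer $b$, we put
$$m_0(b):=\operatorname{lcm}\{n\mid\phi(n)\le b\}\quad\text{and}\quad m(b):=(b+2)^2m_0(b).$$
In the next theorem we choose $K_X$ vertical over $Z$ and require the canonical bundle formula to be an equality of $\Qq$-divisors. This fixes $\Mm^Z$ up to linear equivalence.

\begin{thm}\label{thm: effective}
Let $f:X\to Z$ be a contraction of normal projective varieties whose general fiber $F$ is a Calabi--Yau manifold of dimension $d$. Let $B$ be a vertical $\Qq$-divisor with $K_X+B\sim_{\Qq,Z}0$, and let $\MM$ be the component containing $F$, polarized by an ample divisor on $X$. Assume that
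\begin{enumerate}
\item either $Y$ has no cuspidal divisor, or
\item $\MM$ is of Hermitian type (Definition \ref{defn: hermitian}).
\end{enumerate}
Then for every $b\ge b_d(F)$, the $\mathbf b$-divisor $m(b)\Mm^Z$ descends to a base-point-free Cartier divisor on some birational model of $Z$.
\end{thm}

The constant is independent of the polarization, of $Z$, and of the degenerate fibers of $f$. According to the preprint \cite{Xu26}, smooth projective varieties of dimension at most four with numerically trivial canonical class have bounded Betti numbers. With that result we obtain:

\begin{cor}\label{cor: low dimension}
There is a single positive integer $m$ such that $m\Mm^Z$ is $\mathbf b$-base-point-free for all fibrations as in Theorem \ref{thm: effective} with $d\le4$.
\end{cor}

These results fall short of the full conjecture. We treat only smooth general fibers, and we do not prove that cuspidal divisors never occur, although we know of no example. For such fibers, Theorem \ref{thm: effective} reduces a uniform statement about infinitely many moduli spaces to a qualitative property of each one in codimension one.

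\medskip

\noindent\textbf{Remarks on earlier work}. On $\MM$ itself, Theorem \ref{thm: main}(1) is the cohomological form of the formula for the Ricci curvature of the Weil--Petersson metric (cf. \cite{LS04}). The points at issue here are the sign of $B_Y$ and the behavior along $Y_\infty$. Lemma \ref{lem: lattice} compares logarithmic forms with first-order deformations, a method used in \cite{NS95,Amb05}. The subsolution in the proof of Theorem \ref{thm: non-klt locus} follows the method of \cite{DL17,GL23}. Theorem \ref{thm: cartier} combines the root-of-unity argument of \cite{FM00} with the comparison of Hodge structures along adjacent strata from \cite{BFMT25}.

\section{Preliminaries}

We use the notation of \cite{JLX22} for $\mathbf b$-divisors, generalized (sub-)pairs and their singularities.

\subsection{Generalized pairs}

\begin{thm}\label{thm: glc facts}
Let $(Y,B,\Mm)$ be a glc $\Qq$-g-pair. Let $V$ be either $Y$ or a glc center, $\nu:V^\nu\to V$ its normalization, and $V'$ the union of the glc centers strictly contained in $V$.
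\begin{enumerate}
\item \textup{\cite{LX23}} $Y$ and every union of glc centers are Du Bois, hence seminormal. Moreover, $V\setminus V'$ is normal.
\item \textup{\cite{HL19,LX23}} There is a glc $\Qq$-g-pair on $V^\nu$ whose log canonical divisor is $\Qq$-linearly equivalent to the pullback of $K_Y+B+\Mm_Y$, and whose non-gklt locus is $\nu^{-1}(V')$.
\item \textup{\cite{CLX23}} If $Y$ is projective, $A$ is Cartier, and $A-(K_Y+B+\Mm_Y)$ is ample, then $H^0(Y,A)\to H^0(V,A|_V)$ is surjective.
\end{enumerate}
\end{thm}

\subsection{Variations of Hodge structure}

Let $\tY$ be a smooth projective variety and $D$ a reduced snc divisor. Let $\mathbb V$ be a polarized integral variation of Hodge structure of weight $d$ on $\tY\setminus D$, with unipotent local monodromy. We assume that its Hodge types $(p,q)$ satisfy $p,q\ge0$ and that $F^d$ has rank one. We write $F^p$ also for the canonical extensions of the Hodge bundles, and put
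$$L:=F^d,\qquad M:=\det F^{d-1},\qquad\mathcal G:=\mathcal Hom(F^d,F^{d-1}/F^d).$$
For a component $E$ of $D$, let $N_E$ be the logarithm of the monodromy around $E$.

\begin{thm}[\cite{Sch73,CKS86,Kol85}]\label{thm: hodge facts}
\begin{enumerate}
\item The $F^p$ are vector bundles, and they commute with pullback by morphisms whose image is not contained in $D$. The connection induces a map $\theta:T_{\tY}(-\log D)\to\mathcal G$. Its residue along $E$ is induced by a nonzero multiple of $N_E$.
\item The line bundles $\det F^p$ are nef. If $D=(z_1\cdots z_k=0)$ locally, then the Hodge norms of local generators of $\det F^p$, and their inverses, are bounded by a power of $\sum_i|\log|z_i||$.
\item The curvature form of the Hodge metric on $L$ is a positive multiple of $\|\theta\|^2$. The integral of its top power equals the top self-intersection number of $L$.
\item The fiber of the canonical extension at any point of $\tY$ carries a graded-polarizable limit mixed Hodge structure. Let $C$ be a component of $D$, or a smooth projective curve mapping to $\tY$, and let $W_\bullet$ be the weight filtration at its general point. Then each $\Gr^W_l$ is a polarizable rational variation on an open subset of $C$, with unipotent local monodromy. Its filtered canonical extension is the corresponding graded piece of the filtered bundle pulled back to $C$. At a special point of $C$, the $W_l$ are mixed Hodge substructures, and the structure induced on $\Gr^W_l$ is the limit of this variation.
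\end{enumerate}
\end{thm}

\subsection{Calabi--Yau data}

\begin{defn}\label{defn: datum}
A \emph{Calabi--Yau datum} consists of $(\tY,D,\mathbb V)$ as above and a finite group $G$ acting on it, such that $L$ is semi-ample and $\theta$ is an isomorphism at the generic point. We put $h:=\dim\tY$ and
$$\pi:\tY\longrightarrow Y:=\operatorname{Proj}\bigoplus_{k\ge0}H^0(\tY,L^k)^G.$$
Let $\lambda$ be the ample $\Qq$-divisor class on $Y$ with $\pi^*\lambda\sim_{\Qq}L$. By Theorem \ref{thm: hodge facts}(3), $L$ is big, so $\tY/G\to Y$ is birational.
\end{defn}

\begin{defn}\label{defn: type}
At a general point of a component $E$ of $D$, the line $F^d$ is a summand $I^{d,k}$ of the Deligne splitting of the limit mixed Hodge structure. We have $k>0$ if and only if $N_EF^d\ne0$. We say that $E$ is \emph{at infinite distance} if $k>0$, and \emph{at finite distance} otherwise (cf. \cite{Wan97}). We let $Y_\infty$ be the image under $\pi$ of the components at infinite distance.

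By Schmid's norm estimate, if $E=(t=0)$, then near a general point of $E$ the squared norm of a generator of $L$ grows like $|\log|t||^k$.
\end{defn}

\begin{deflem}\label{deflem: pair}
A Calabi--Yau datum determines a sub-glc $\Qq$-g-sub-pair $(Y,B_Y,\Mm)$ with $K_Y+B_Y+\Mm_Y\sim_{\Qq}(h+1)\lambda$.
\end{deflem}
\begin{proof}
We have $\det\mathcal G=M-(h+1)L$. Thus $\det\theta$ is a nonzero $G$-invariant section of $K_{\tY}+D+M-(h+1)L$. Let $R\ge0$ be its divisor and put $\tB:=D-R$. Then
$$K_{\tY}+\tB+M\sim(h+1)L,$$
and $(\tY,\tB)$ is sub-lc because $\tB\le D$.

Let $q:\tY\to\overline Y:=\tY/G$ be the quotient map. Write $K_{\tY}+\tB=q^*(K_{\overline Y}+B_{\overline Y})$ and $M\sim_{\Qq}q^*M_{\overline Y}$. Then $(\overline Y,B_{\overline Y})$ is sub-lc, $M_{\overline Y}$ is nef, and $K_{\overline Y}+B_{\overline Y}+M_{\overline Y}$ is $\Qq$-linearly equivalent to the pullback of $(h+1)\lambda$. We let $B_Y$ be the pushforward of $B_{\overline Y}$, and $\Mm$ the $\mathbf b$-divisor determined by $M_{\overline Y}$.
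\end{proof}

This construction is compatible with generically finite pullback. Let $S'\dashrightarrow\tY$ be a dominant generically finite map from a normal variety. Let $Q'\subset S'$ be a prime divisor dominating a prime divisor $P\subset Y$, with ramification index $e'$. By the chain rule and the Hurwitz formula,
\begin{equation}\label{eq: coefficient}
e'(1-\mult_PB_Y)=1+\operatorname{ord}_{Q'}\det\bigl(\theta:T_{S'}\dashrightarrow\mathcal G|_{S'}\bigr).
\end{equation}

\subsection{Moduli spaces}\label{subsec: moduli}

The stack $\MM$ is a smooth separated Deligne--Mumford stack with quasi-projective coarse space. It carries the variation $\mathbb V$ of primitive cohomology in degree $d$. Contraction with a volume form identifies the polarized first-order deformations of $F$ with $H^{d-1,1}_{\rm prim}(F)$, so $\theta$ is an isomorphism everywhere on $\MM$.

Let $\MM'\to\MM$ be the connected Galois cover trivializing $\mathbb V/3\mathbb V$, and let $G$ be its group. An automorphism of a point of $\MM'$ has finite order and is trivial modulo $3$. It therefore acts trivially on $\mathbb V$, and hence on the tangent space. So the coarse space of $\MM'$ is smooth and $\mathbb V$ descends to it.

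Choose a $G$-equivariant projective snc compactification $(\tY,D)$ of this coarse space. The local monodromy is quasi-unipotent and trivial modulo $3$, hence unipotent. On a generically finite cover of $\tY$ carrying a family, $L$ becomes a moduli part, so $L$ is semi-ample by \cite{BFMT25}. We obtain a Calabi--Yau datum, and its variety $Y$ is the Baily--Borel compactification.

\begin{defn}\label{defn: cuspidal}
Let $k$ be a positive integer. In the Hilbert scheme, consider the manifolds $F\subset\mathbb P^n$ embedded by a complete linear system such that $(F,\frac1k[\Oo_F(1)])\in\MM$. In the reduced closure of this locus, let $H_k$ be the open subset of varieties that have canonical Gorenstein singularities and are embedded by a complete linear system. Let $\nu:H_k^\nu\to H_k$ be the normalization.

A prime divisor $P\subset Y$ is \emph{cuspidal} if, for some $k$, there is a prime divisor $Q\subset H_k^\nu$ that dominates $P$ under $H_k^\nu\dashrightarrow Y$, and $\nu$ is ramified at the generic point of $Q$.
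\end{defn}

\begin{defn}[cf. \cite{FL13}]\label{defn: hermitian}
We say that $\MM$ is \emph{of Hermitian type} if the period map sends its universal cover into a closed horizontal submanifold $\mathcal D$ of the period domain such that
\begin{enumerate}
\item $\mathcal D$ is a Hermitian symmetric domain of dimension $h$, homogeneous under its stabilizer in the real isometry group of the polarized lattice, and
\item the stabilizer $\Gamma$ of $\mathcal D$ in the integral isometry group acts on $\mathcal D$ as an arithmetic group.
\end{enumerate}
\end{defn}

\section{The generalized pair: the finite distance case}

In this section we show that, at finite distance, only cuspidal divisors can have negative coefficient. The main point is that the Hodge-theoretic lattice $\mathcal G$ consists of first-order deformations that remain regular on the smooth part of the singular fiber.

\begin{lem}\label{lem: lattice}
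Let $T$ be the spectrum of the local ring of a smooth curve at a closed point. Let $f:\XX\to T$ be a flat projective morphism whose geometric generic fiber is a Calabi--Yau manifold and whose special fiber $X_0$ has canonical Gorenstein singularities. Let $U\subset\XX$ be the smooth locus of $f$. Then $H^1(X_0,\Oo_{X_0})=0$ and $H^0(X_0,T_{X_0})=0$. After a finite base change, the following also hold.
\begin{enumerate}
\item $L=f_*\omega_{\XX/T}$.
\item The module $H^1(U,T_{U/T})$ is torsion-free. It contains $\mathcal G$ under the natural identification over the generic point.
\end{enumerate}
\end{lem}
\begin{proof}
The line bundle $\omega_{\XX/T}$ is trivial on the generic fiber and $X_0$ is integral. So $\omega_{\XX/T}$ is trivial; let $\Omega$ be a generator. Since $X_0$ is Du Bois, $h^1(\Oo)$ is constant in the family \cite{KK10}. Thus $H^1(X_0,\Oo)=0$, and $H^{d-1}(X_0,\Oo)=0$ by duality.

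Put $U_0:=U\cap X_0$ and let $X_0'\to X_0$ be a resolution. Contraction with $\Omega$ and the extension theorem for forms on klt varieties \cite{GKKP11} give
$$H^0(X_0,T_{X_0})=H^0(U_0,T_{U_0})\cong H^0(U_0,\Omega^{d-1}_{U_0})=H^0(X_0',\Omega^{d-1}_{X_0'}).$$
The last space is conjugate to $H^{d-1}(X_0',\Oo)=H^{d-1}(X_0,\Oo)=0$. The kernel of a uniformizer on $H^1(U,T_{U/T})$ is a quotient of $H^0(U_0,T_{U_0})$. Hence this module is torsion-free, before and after any base change.

Take a log resolution of $(\XX,X_0)$ that is an isomorphism over $U$, and apply semistable reduction. The toroidal modifications involved do not change the pullback of $U$. After a base change, we thus have a semistable model $g:\XX'\to T$ and a birational morphism $\XX'\to\XX$ that is an isomorphism over $U$. By \cite{Ste76}, the graded pieces of the canonical extension of $H^d$ are the sheaves $R^{d-p}g_*\Omega^p_{\XX'/T}(\log)$.

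By inversion of adjunction, $(\XX,X_0)$ is plt. So $\Omega$ is a section of $\Omega^d_{\XX'/T}(\log)$. It does not vanish on $U_0$, so it generates $L$. This proves (1).

Evaluating at $\Omega$ and restricting to $U$ gives maps
$$\mathcal G\hookrightarrow H^1(\XX',\Omega^{d-1}_{\XX'/T}(\log))\longrightarrow H^1(U,\Omega^{d-1}_{U/T})\cong H^1(U,T_{U/T}).$$
The last isomorphism is contraction with $\Omega$, which has no zeros on $U$. Over the generic point, the composition is the natural inclusion. This proves (2).
\end{proof}

For the rest of this section we use the datum of Subsection \ref{subsec: moduli}.

\begin{lem}\label{lem: hilbert}
Each $H_k^\nu\dashrightarrow Y$ is a morphism. If $E$ is a component of $D$ at finite distance and $P:=\pi(E)$ is a divisor, then $P$ is dominated by a prime divisor of some $H_k^\nu$.
\end{lem}
\begin{proof}
We work on one component of $H_k^\nu$. Let $H''\to H_k^\nu$ be a resolution on which the map to $Y$ is a morphism. Let $H'\to H''$ be a smooth alteration on which this map lifts to $\tY$. Apply Lemma \ref{lem: lattice}(1) to general curves transversal to the prime divisors of $H'$. It shows that the pullback of $L$ to $H'$ is the pullback of the line bundle on $H_k$ given by relative volume forms. Hence $\lambda$ has degree zero on every curve in a fiber of $H''\to H_k^\nu$. These fibers are connected and $\lambda$ is ample, so the map descends to $H_k^\nu$.

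Take a curve transversal to $E$ at a general point $w$. On a cover of the punctured curve we have a polarized family whose limit satisfies $NF^d=0$. By \cite{Wan97,Tos15,Tak15}, after a base change this family has a birational model $\XX\to T$ with $K_{\XX}\sim0$ whose special fiber has canonical singularities.

Replace $\XX$ by the relative ample model of the birational transform of the polarization, which exists by \cite{BCHM10}. This restores the original polarized generic fiber. The modification is crepant for $(\XX,X_0)$ and extracts no divisor. So the pair stays plt, and the new special fiber is again canonical and Gorenstein.

A multiple of the polarization now defines a map $T\to H_k$ for some $k$. It lifts to $H_k^\nu$ and sends the closed point to a point over $\pi(w)$. Thus the images of the countably many $H_k^\nu$ cover a dense open subset of $P$, and one of them contains the generic point of $P$. Since $P$ is Cartier at its generic point, some prime divisor of this $H_k^\nu$ dominates $P$.
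\end{proof}

\begin{thm}\label{thm: finite distance}
Let $E$ be a component of $D$ at finite distance such that $P:=\pi(E)$ is a divisor. If $P$ is not cuspidal, then $\mult_PB_Y\ge0$.
\end{thm}
\begin{proof}
\noindent\textbf{Step 1}. We construct a family with injective Kodaira--Spencer map.

Let $Q\subset H_k^\nu$ be given by Lemma \ref{lem: hilbert}. Let $z\in Q$ be a general point, with corresponding variety $X_0\subset\mathbb P^n$. Then $H_k^\nu$ and $Q$ are smooth at $z$. Since $P$ is not cuspidal, $T_zH_k^\nu$ injects into the tangent space of the Hilbert scheme.

An embedded first-order deformation of $X_0$ is abstractly trivial exactly when it comes from $H^0(X_0,T_{\mathbb P^n}|_{X_0})$. By the Euler sequence, linear normality and $H^1(X_0,\Oo)=0$, this space is $\mathfrak{pgl}_{n+1}$. The stabilizer of $z$ in $\mathrm{PGL}_{n+1}$ is finite because $H^0(X_0,T_{X_0})=0$.

Let $S\subset H_k^\nu$ be a smooth locally closed slice through $z$, transversal to the orbit. It has dimension $h$. The divisor $Q$ is $\mathrm{PGL}_{n+1}$-invariant, so $Q_S:=Q\cap S$ is smooth at $z$ and dominates $P$. After shrinking $S$, the Kodaira--Spencer map of the family over $S$ is injective at every point of $Q_S$.

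A first-order deformation of a normal variety is the pushforward of its restriction to the smooth locus. Therefore
\begin{equation}\label{eq: injective}
T_sS\longrightarrow H^1(X_s^{\rm reg},T_{X_s^{\rm reg}})\quad\text{is injective for all }s\in Q_S.
\end{equation}

\medskip

\noindent\textbf{Step 2}. We compare $T_S$ with $\mathcal G$.

Let $p:S'\to S$ be the normalization in a component of the cover induced by $\MM'\to\MM$. Let $Q'$ be a prime divisor over $Q_S$, with ramification index $e$. Take a curve germ transversal to $Q'$ at a general point, and let $T$ be a cover of it to which Lemma \ref{lem: lattice} applies. Let $\tau$ be a uniformizer of $T$. The Kodaira--Spencer map of the smooth locus of the family over $S$ pulls back to a map
$$\kappa:T_S|_T\longrightarrow H^1(U,T_{U/T}),$$
which agrees with $\theta$ over the generic point.

Let $\eta\in\mathcal G|_T$, viewed in $H^1(U,T_{U/T})$ by Lemma \ref{lem: lattice}(2). This module is torsion-free and $\theta$ is generically an isomorphism. So we may write $\tau^j\eta=\kappa(v)$ with $v\in T_S|_T$ and $j\ge0$ minimal. If $j>0$, then $v$ is nonzero at the closed point by minimality, while $\kappa(v)$ restricts to zero on $U_0$. This contradicts \eqref{eq: injective}.

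Hence $\mathcal G|_T\subset\theta(T_S|_T)$. It follows that the determinant of $p^*T_S\dashrightarrow\mathcal G|_{S'}$ has order at most $0$ along $Q'$.

\medskip

\noindent\textbf{Step 3}. We compute the coefficient.

The determinant of $T_{S'}\to p^*T_S$ has order $e-1$ along $Q'$. Let $e_S\ge1$ be the ramification index of $Q_S$ over $P$. By Step 2 and \eqref{eq: coefficient},
$$ee_S(1-\mult_PB_Y)\le e.$$
Thus $\mult_PB_Y\ge1-1/e_S\ge0$.
\end{proof}

\section{The generalized pair: the infinite distance case}

In this section we complete the proofs of Theorem \ref{thm: main} and Corollary \ref{cor: singularities}. The next two results hold for any Calabi--Yau datum.

\begin{lem}\label{lem: infinite distance}
Let $E$ be a component of $D$.
\begin{enumerate}
\item If $E$ is at finite distance, then $\mult_E\tB\le0$.
\item If $E$ is at infinite distance and $\pi(E)$ is a divisor, then $\mult_E\tB=\mult_{\pi(E)}B_Y=1$.
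\end{enumerate}
\end{lem}
\begin{proof}
Write $E=(t=0)$ near a general point $w$, and let $\omega$ generate $L$. Up to a nonzero constant, $\theta(t\partial_t)\omega$ is the class of $N_E\omega$ at $w$. If $E$ is at finite distance, this class is zero. So $\det\theta$ vanishes along $E$, which gives (1).

In case (2) we have $\omega(w)\in I^{d,k}$ with $k>0$. By Theorem \ref{thm: hodge facts}(4), $L|_E$ is the top Hodge bundle of the variation $\Gr^W_{d+k}$. It is nef and big because $\pi(E)$ is a divisor. By Theorem \ref{thm: hodge facts}(3) applied to this variation, the induced map
$$T_wE\longrightarrow\Gr_F^{d-1}\Gr^W_{d+k},\qquad v\longmapsto\theta(v)\omega,$$
is injective. On the other hand, $N_E\omega$ is a nonzero element of $I^{d-1,k-1}$. It is nonzero in $\Gr_F^{d-1}$ and lies in $W_{d+k-2}$.

Hence $\theta$ is injective on the fiber of $T_{\tY}(-\log D)$ at $w$. Both bundles have rank $h$, so $\det\theta$ does not vanish along $E$. This gives $\mult_E\tB=1$, and \eqref{eq: coefficient} gives $\mult_{\pi(E)}B_Y=1$.
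\end{proof}

The components of $Y_\infty$ usually have large codimension, and Lemma \ref{lem: infinite distance} says nothing about them. We produce glc places over them by a global argument.

\begin{thm}\label{thm: non-klt locus}
We have $\Ngklt(Y,B_Y,\Mm)=Y_\infty$.
\end{thm}
\begin{proof}
We may assume that $h>0$. The coefficients of $\tB$ are integers that are at most $1$. Put $D_1:=\tB^{=1}$. Then $\Ngklt(Y,B_Y,\Mm)=\pi(D_1)$, and this is contained in $Y_\infty$ by Lemma \ref{lem: infinite distance}(1). It remains to prove the opposite inclusion.

Choose a smooth metric $h_0$ on $L$ with semipositive curvature form $\alpha$, and write the Hodge metric as $h_0e^{-\varphi}$. For an $\alpha$-psh function $v$, let $\MA(v)$ be the non-pluripolar product $(\alpha+dd^cv)^h$. Locally, put $\rho:=2+\sum|\log|z_i||$, where $D=(\prod z_i=0)$.

By Theorem \ref{thm: hodge facts}(2)(3), we have $|\varphi|\le C\log\rho$, so $\varphi$ extends to an $\alpha$-psh function on $\tY$, and it has full Monge--Amp\`ere mass. The density of $\MA(\varphi)$ is a constant multiple of the squared Hodge norm of $\det\theta$. It is positive almost everywhere, and it is bounded by
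$$C\rho^C\prod_{(z_i=0)\subset D_1}|z_i|^{-2}.$$

Choose $k>0$ and sections $s_j\in H^0(\tY,L^k)^G$ whose common zero set is $\pi^{-1}(\pi(D_1))$. The function $\psi:=\frac1k\log\sum|s_j|_{h_0}^2$ is $\alpha$-psh. Each $s_j$ vanishes on $D_1$, so the measure
$$\mu:=2^he^{k\psi-2k\varphi}\MA(\varphi)$$
has density bounded by a power of $\rho$. In particular, the density lies in $L^2$. Since $\alpha$ is semipositive and big, \cite[Theorem 4.1]{EGZ09} provides a bounded $\alpha$-psh function $u$ with $\MA(u)=e^{ku}\mu$. For $v:=\frac12(u+\psi)$ we obtain
\begin{equation}\label{eq: subsolution}
\MA(v)\ge2^{-h}\MA(u)=e^{2k(v-\varphi)}\MA(\varphi).
\end{equation}

Both $\varphi$ and $\max(\varphi,v)$ have full mass. The comparison principle \cite[Corollary 2.3]{BEGZ10} for these two functions gives
$$\int_{\{\varphi<v\}}\MA(v)\le\int_{\{\varphi<v\}}\MA(\varphi).$$
Together with \eqref{eq: subsolution}, this shows that $\{\varphi<v\}$ has measure zero for $\MA(\varphi)$, and hence for Lebesgue measure. Therefore $\varphi\ge\frac12\psi-C$ on $\tY\setminus D$.

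Now let $E$ be at infinite distance. By the norm estimate in Definition \ref{defn: type}, $\varphi$ tends to $-\infty$ at a general point of $E$. So $\psi=-\infty$ there, which means that $\pi(E)\subset\pi(D_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Parts (1) and (2) are Definition-Lemma \ref{deflem: pair} and Theorem \ref{thm: non-klt locus}. For (3), let $P\subset Y$ be a prime divisor that is not cuspidal, and let $E\subset\tY$ be a prime divisor dominating it. If $E\not\subset D$, then $\theta$ is an isomorphism at the generic point of $E$, and \eqref{eq: coefficient} gives $\mult_PB_Y\ge0$. If $E\subset D$, the same inequality follows from Theorem \ref{thm: finite distance} or Lemma \ref{lem: infinite distance}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: singularities}]
By Theorem \ref{thm: main}, $(Y,B_Y,\Mm)$ is a glc g-pair near $y$, and its non-gklt locus is $Y_\infty$. So (1) follows from Theorem \ref{thm: glc facts}(1). Part (2) holds because a gklt g-pair is locally of klt type.

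For (3), recall that the Griffiths bundle $\sum_p\det F^p$ is semi-ample on $\tY$ \cite{BFMT25}. The polarization gives $\det F^p\sim_{\Qq}\det F^{d+1-p}$. So for $d=2,3,4$ the Griffiths bundle is $\Qq$-linearly equivalent to $L+M$, $2L+M$ and $2L+2M$ respectively. In each case $M+2L$ is semi-ample. Take a general member of a large multiple of the corresponding class on $\tY/G$, divide by that multiple, and add its pushforward to $B_Y$. By Bertini's theorem, the resulting divisor $\Delta$ has the required properties.
\end{proof}

\section{Effective adjunction}

In this section we prove Theorem \ref{thm: effective} and Corollary \ref{cor: low dimension}. We first bound the Cartier index of $\lambda$ on $Y$.

\begin{thm}\label{thm: cartier}
Consider a Calabi--Yau datum with $\operatorname{rank}\mathbb V\le b$, and put $m_0:=m_0(b)$. Then $A:=(\pi_*L^{m_0})^G$ is an ample line bundle on $Y$, and $\pi^*A=L^{m_0}$.
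\end{thm}
\begin{proof}
Let $w\in\tY$ and $0\ne\omega\in L_w$. Let $l$ be the weight of $\omega$ in the limit mixed Hodge structure at $w$, and let $\bar\omega$ be its class in $\Gr^W_l$. The rational structure of $\Gr^W_l$ does not depend on local coordinates. We put
$$\Pi(\omega):=\{\beta(\bar\omega)\mid\beta\in\Hom(\Gr^W_l\mathbb V_{\Qq},\Qq)\}\subset\Cc.$$
This is a nonzero $\Qq$-vector space of dimension at most $b$. We have $\Pi(g\omega)=\Pi(\omega)$ for $g\in G$, and $\Pi(c\omega)=c\Pi(\omega)$ for $c\in\Cc^*$.

\medskip

\noindent\textbf{Step 1}. Let $C\to\tY$ be a morphism from a smooth projective curve, and let $\omega$ be a nowhere vanishing section of $L|_C$. We show that $\Pi(\omega(c))$ does not depend on $c\in C$.

Let $W_\bullet$ be the weight filtration at the general point of $C$, and $l$ the weight of $\omega$ there. Let $\mathbb H:=\Gr^W_l$ be the resulting variation on an open subset $C^0\subset C$. Its top Hodge bundle is $L|_C$, which has degree zero. So $L|_{C^0}$ is a unitary flat subbundle. Its local monodromy is both unitary and unipotent, hence trivial. A holomorphic section of a unitary flat line bundle on $C$ is flat. Thus $\bar\omega$ is a flat section of $\mathbb H_{\Cc}$, and $\Pi(\omega)$ is constant on $C^0$.

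Now let $c\in C\setminus C^0$, and let $W'_\bullet$ be the weight filtration at $c$. By the theorem of the fixed part, the invariant sections of $\mathbb H$ form a constant direct summand defined over $\Qq$. This summand contains $\bar\omega$. So $\bar\omega$ has weight $l$ in the limit $\mathbb H_c$, and its class in $\Gr^{W'}_l\mathbb H_c$ has the same space of rational periods as on $C^0$.

By Theorem \ref{thm: hodge facts}(4), $W_l\to\mathbb H_c$ is a surjection of mixed Hodge structures. Hence $\omega(c)$ has $W'$-weight $l$. The surjection $\Gr^{W'}_lW_l\to\Gr^{W'}_l\mathbb H_c$ of polarizable Hodge structures splits. Since $F^d$ has dimension one, any splitting sends the class of $\bar\omega$ to the class of $\omega(c)$. Finally, $\Gr^{W'}_lW_l$ is a rational subspace of $\Gr^{W'}_l\mathbb V$. Therefore $\Pi(\omega(c))$ equals the value of $\Pi(\omega)$ on $C^0$.

\medskip

\noindent\textbf{Step 2}. We construct a local generator at a given point $y\in Y$.

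Choose $s\in H^0(\tY,L^k)^G$ that does not vanish over $y$, and let $Y_s\subset Y$ be the affine open set where $s\ne0$. Consider the $\mu_k$-torsor
$$\widehat Y:=\{\omega\in L\mid\omega^k=s\}\longrightarrow\pi^{-1}(Y_s),$$
and put $\Sigma:=\operatorname{Spec}H^0(\widehat Y,\Oo)^G$. Then $\Sigma/\mu_k=Y_s$. The points of $\Sigma$ over $y$ are the $G$-orbits of connected components of the fiber of $\widehat Y$ over $y$, and they form a single $\mu_k$-orbit. Let $\mu_n$ be their common stabilizer.

Each of these connected components is projective, so $\Pi$ is constant on it by Step 1. Thus $\mu_n$ preserves a nonzero $\Qq$-subspace of $\Cc$ of dimension at most $b$. This subspace is a vector space over $\Qq(\mu_n)$. Hence $\phi(n)\le b$, and $n$ divides $m_0$.

The character $\zeta\mapsto\zeta^{-m_0}$ of $\mu_k$ is therefore trivial on $\mu_n$. So there is a regular function $u$ on $\Sigma$ with this character that is nonzero at all points over $y$. Then $u\omega^{m_0}$ descends to a $G$-invariant section of $L^{m_0}$ over $Y_s$ that has no zero on $\pi^{-1}(y)$. Since $(\pi_*\Oo_{\tY})^G=\Oo_Y$, the theorem follows.
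\end{proof}

\begin{thm}\label{thm: free}
In the setting of Theorem \ref{thm: cartier}, assume that $B_Y\ge0$. Then $nA$ is base-point-free for every $n\ge(h+2)^2$. In particular, $L^{m(b)}$ is generated by its $G$-invariant sections.
\end{thm}
\begin{proof}
By assumption, $(Y,B_Y,\Mm)$ is a glc g-pair, and $K_Y+B_Y+\Mm_Y\sim_{\Qq}\frac{h+1}{m_0}A$. Fix $y\in Y$. Let $V$ be a glc center of the smallest dimension through $y$, or $V:=Y$ if there is none. With the notation of Theorem \ref{thm: glc facts}, we have $y\notin V'$. By part (3) of that theorem, it suffices to find a section of $nA|_V$ that does not vanish at $y$. We may assume that $\dim V>0$.

Consider the g-pair on $V^\nu$ given by Theorem \ref{thm: glc facts}(2). On a resolution, the sum of its nef part and the pullback of $\frac12A$ is nef and big. Write this sum as a general ample $\Qq$-divisor plus a sufficiently small effective one, and push forward. We obtain a pair $(V^\nu,\Theta)$ with
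$$K_{V^\nu}+\Theta\sim_{\Qq}\Bigl(\frac{h+1}{m_0}+\frac12\Bigr)\nu^*A,$$
whose non-klt locus is $\nu^{-1}(V')$. In particular, it is klt at $y$.

Since $A$ is ample and Cartier, it has degree at least $1$ on every subvariety. We apply the Angehrn--Siu construction \cite[Theorem 6.4]{Kol97}, which requires the pair to be klt only at $y$. It gives an effective $\Theta'\sim_{\Qq}\frac{h(h+1)+1}2\nu^*A$ such that $y$ is an isolated point of the non-klt locus of $(V^\nu,\Theta+\Theta')$.

As $n>h+2+\frac{h(h+1)}2$, the divisor $n\nu^*A-(K_{V^\nu}+\Theta+\Theta')$ is ample. By Nadel vanishing, $n\nu^*A$ has a section that is nonzero at $y$ and vanishes on the rest of the non-klt locus, hence on $\nu^{-1}(V')$. The map $\nu$ is an isomorphism over $V\setminus V'$ and $V$ is seminormal. So this section descends to $V$.

The last assertion follows because $h\le b$.
\end{proof}

\begin{lem}\label{lem: hermitian}
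If $\MM$ is of Hermitian type, then its variation is pulled back from a Calabi--Yau datum whose boundary $B_Y$ is effective.
\end{lem}
\begin{proof}
Let $\Gamma'\subset\Gamma$ be the subgroup acting trivially modulo $3$, and put $G_0:=\Gamma/\Gamma'$. The quotient $\Gamma'\backslash\mathcal D$ is smooth and quasi-projective. Let $(\tY_0,D_0)$ be a $G_0$-equivariant projective snc compactification of it.

By Borel's theorem, the period map $\tY\setminus D\to\Gamma'\backslash\mathcal D$ is algebraic. It is an immersion between manifolds of the same dimension, hence dominant. So the Hodge bundle on $\tY_0$ is semi-ample, since its pullback to a birational model of $\tY$ is. Moreover, $\theta$ is an isomorphism at some point of $\mathcal D$, and hence everywhere by homogeneity. We thus have a Calabi--Yau datum.

By \eqref{eq: coefficient} and Lemma \ref{lem: infinite distance}(2), it suffices to show that no component $E=(t=0)$ of $D_0$ is at finite distance. If one were, Theorem \ref{thm: hodge facts}(1)(2) would give $\|\theta(\partial_t)\|\le C|\log|t||^C$. A radial path ending on $E$ would then have finite length for the metric $\|\theta\|^2$. But this metric is invariant on $\mathcal D$, hence complete on $\Gamma'\backslash\mathcal D$. This is a contradiction.
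\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: effective}]
In case (1) we use the datum of Subsection \ref{subsec: moduli}, whose boundary is effective by Theorem \ref{thm: main}(3). In case (2) we use the datum of Lemma \ref{lem: hermitian}. Put $m:=m(b)$. By Theorem \ref{thm: free}, $L^m$ is generated by invariant sections $s_0,\dots,s_r$.

Our choice of $K_X$ and $K_Z$ determines a relative volume form $\Omega$ over the generic point of $Z$. The $s_j$ are invariant, so they define sections of the $m$-th power of the Hodge bundle on $\MM$. Their pullbacks are therefore of the form $u_j\Omega^m$ with $u_j\in\Cc(Z)$.

Choose a smooth birational model $Z''$ of $Z$ to which $\Mm^Z$ descends and on which $(u_0:\dots:u_r)$ is a morphism. Choose a smooth alteration $Z'\to Z''$ such that the classifying map lifts to a morphism $Z'\to\tY$ and the degeneration locus is snc. By the Hodge-theoretic description of the moduli part \cite{Kaw98,Amb05}, the pullback of $\Mm^Z_{Z''}$ to $Z'$ is the divisor of $\Omega$, viewed as a rational section of $L|_{Z'}$.

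The sections $u_j\Omega^m$ generate $L^m|_{Z'}$. Hence
$$m\Mm^Z_{Z''}=-\min_{u_j\ne0}\operatorname{div}(u_j),$$
since the two sides agree after pullback to $Z'$. The right-hand side is Cartier and base-point-free.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: low dimension}]
By \cite{Xu26}, there is an integer $b$ with $b_d(F)\le b$ for every Calabi--Yau manifold $F$ of dimension $d\le4$. Take $m:=m(b)$ in Theorem \ref{thm: effective}.
\end{proof}

\section{Example}

The following example shows that Corollary \ref{cor: singularities} is not a formal property of Calabi--Yau data. Some input from deformation theory, such as Lemma \ref{lem: lattice}, is necessary.

\begin{ex}
Let $C$ be the compact modular curve of level $3$, and put $Y_1:=C\times C$. The tensor product of the two standard variations of weight one is a Calabi--Yau datum with $d=h=2$, trivial group, and ample Hodge bundle $L_1$.

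Fix an interior point $x\in Y_1$. For $k\gg0$, choose a curve in $|4kL_1|$ that has an ordinary quadruple point at $x$ and is otherwise general. Let $Y\to Y_1$ be the cyclic cover of degree $4$ branched along it. Pulling the variation back to a log resolution of $Y$ gives another Calabi--Yau datum, whose associated variety is $Y$.

By \eqref{eq: coefficient}, the ramification curve has coefficient $-3$ in $B_Y$. The point of $Y$ over $x$ does not lie in $Y_\infty$. It is a surface singularity of multiplicity $4$ in $\Cc^3$, so it is Gorenstein and not lc. Hence it is not Du Bois.
\end{ex}

\begin{thebibliography}{BCHM10}

\bibitem[ABB+23]{ABB+23} K. Ascher, D. Bejleri, H. Blum, K. DeVleming, G. Inchiostro, Y. Liu, and X. Wang, \textit{Moduli of boundary polarized Calabi--Yau pairs}, arXiv:2307.06522.

\bibitem[Ale96]{Ale96} V. Alexeev, \textit{Log canonical singularities and complete moduli of stable pairs}, arXiv:alg-geom/9608013.

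\bibitem[Amb05]{Amb05} F. Ambro, \textit{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. \textbf{141} (2005), 385--403.

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon, and J. McKernan, \textit{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BEGZ10]{BEGZ10} S. Boucksom, P. Eyssidieux, V. Guedj, and A. Zeriahi, \textit{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. \textbf{205} (2010), 199--262.

\bibitem[BFMT25]{BFMT25} B. Bakker, S. Filipazzi, M. Mauri, and J. Tsimerman, \textit{Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov}, arXiv:2508.19215.

\bibitem[CKS86]{CKS86} E. Cattani, A. Kaplan, and W. Schmid, \textit{Degeneration of Hodge structures}, Ann. of Math. \textbf{123} (1986), 457--535.

\bibitem[CLX23]{CLX23} B. Chen, J. Liu, and L. Xie, \textit{Vanishing theorems for generalized pairs}, arXiv:2305.12337.

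\bibitem[DL17]{DL17} E. Di Nezza and C. H. Lu, \textit{Complex Monge--Amp\`ere equations on quasi-projective varieties}, J. Reine Angew. Math. \textbf{727} (2017), 145--167.

\bibitem[EFG+25]{EFG+25} P. Engel, S. Filipazzi, F. Greer, M. Mauri, and R. Svaldi, \textit{Boundedness of some fibered K-trivial varieties}, arXiv:2507.00973.

\bibitem[EGZ09]{EGZ09} P. Eyssidieux, V. Guedj, and A. Zeriahi, \textit{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. \textbf{22} (2009), 607--639.

\bibitem[FL13]{FL13} R. Friedman and R. Laza, \textit{Semialgebraic horizontal subvarieties of Calabi--Yau type}, Duke Math. J. \textbf{162} (2013), 2077--2148.

\bibitem[FM00]{FM00} O. Fujino and S. Mori, \textit{A canonical bundle formula}, J. Differential Geom. \textbf{56} (2000), 167--188.

\bibitem[Fuj03]{Fuj03} O. Fujino, \textit{A canonical bundle formula for certain algebraic fiber spaces and its applications}, Nagoya Math. J. \textbf{172} (2003), 129--171.

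\bibitem[GKKP11]{GKKP11} D. Greb, S. Kebekus, S. J. Kov\'acs, and T. Peternell, \textit{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011), 87--169.

\bibitem[GL23]{GL23} V. Guedj and C. H. Lu, \textit{Quasi-plurisubharmonic envelopes 3: Solving Monge--Amp\`ere equations on hermitian manifolds}, J. Reine Angew. Math. \textbf{800} (2023), 259--298.

\bibitem[HL19]{HL19} J. Han and W. Liu, \textit{On a generalized canonical bundle formula for generically finite morphisms}, arXiv:1905.12542.

\bibitem[HLS26]{HLS26} Z. Hu, K. Liu, and Y. Shen, \textit{Semiampleness of Hodge line bundles and b-semiampleness of the moduli part}, arXiv:2611.12744.

\bibitem[JLX22]{JLX22} J. Jiao, J. Liu, and L. Xie, \textit{On generalized lc pairs with b-log abundant nef part}, arXiv preprint, 2022.

\bibitem[Kaw98]{Kaw98} Y. Kawamata, \textit{Subadjunction of log canonical divisors, II}, Amer. J. Math. \textbf{120} (1998), 893--899.

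\bibitem[KK10]{KK10} J. Koll\'ar and S. J. Kov\'acs, \textit{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. \textbf{23} (2010), 791--813.

\bibitem[Kol85]{Kol85} J. Koll\'ar, \textit{Subadditivity of the Kodaira dimension: fibers of general type}, in Algebraic geometry, Sendai, 1985, Adv. Stud. Pure Math. \textbf{10}, 361--398.

\bibitem[Kol97]{Kol97} J. Koll\'ar, \textit{Singularities of pairs}, in Algebraic geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. \textbf{62}, Part 1 (1997), 221--287.

\bibitem[LS04]{LS04} Z. Lu and X. Sun, \textit{Weil--Petersson geometry on moduli space of polarized Calabi--Yau manifolds}, J. Inst. Math. Jussieu \textbf{3} (2004), 185--229.

\bibitem[LX23]{LX23} J. Liu and L. Xie, \textit{Semi-ampleness of NQC generalized log canonical pairs}, Adv. Math. \textbf{427} (2023), 109126.

\bibitem[Nam94]{Nam94} Y. Namikawa, \textit{On deformations of Calabi--Yau 3-folds with terminal singularities}, Topology \textbf{33} (1994), 429--446.

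\bibitem[NS95]{NS95} Y. Namikawa and J. H. M. Steenbrink, \textit{Global smoothing of Calabi--Yau threefolds}, Invent. Math. \textbf{122} (1995), 403--419.

\bibitem[PS09]{PS09} Y. G. Prokhorov and V. V. Shokurov, \textit{Towards the second main theorem on complements}, J. Algebraic Geom. \textbf{18} (2009), 151--199.

\bibitem[Sch73]{Sch73} W. Schmid, \textit{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[Ste76]{Ste76} J. H. M. Steenbrink, \textit{Limits of Hodge structures}, Invent. Math. \textbf{31} (1976), 229--257.

\bibitem[Tak15]{Tak15} S. Takayama, \textit{On moderate degenerations of polarized Ricci-flat K\"ahler manifolds}, J. Math. Sci. Univ. Tokyo \textbf{22} (2015), 469--489.

\bibitem[Tos15]{Tos15} V. Tosatti, \textit{Families of Calabi--Yau manifolds and canonical singularities}, Int. Math. Res. Not. (2015), 10586--10594.

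\bibitem[Wan97]{Wan97} C.-L. Wang, \textit{On the incompleteness of the Weil--Petersson metric along degenerations of Calabi--Yau manifolds}, Math. Res. Lett. \textbf{4} (1997), 157--171.

\bibitem[Xu26]{Xu26} K. Xu, \textit{Picard ranks and Hodge numbers of Calabi--Yau varieties}, arXiv:2611.30618.

\end{thebibliography}
\end{document}
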